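\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Claim}[Thm]{Claim}
\newcommand{\C}{\mathbf{C}}
\newcommand{\git}{/\hspace{-0.1cm}/}

\begin{document}

\begin{center}
{\bf Factorial isolated symplectic singularities of dimension six and eight without Hamiltonian torus action}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.2cm}

\begin{abstract}
We construct conical symplectic varieties of dimension 6 and 8 which have an isolated singularity, are factorial, have 2-connected link, and admit no continuous graded symmetry except the scaling. They are Hamiltonian reductions of vector spaces by $SL_2 \times SL_2 \times SL_2$. They give contact Fano orbifolds of Picard number one without vector fields, and compact 3-Sasakian manifolds of dimension 11 and 15 with finite automorphism group.

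MSC2020: 14B05, 14J45, 14L30, 53C25, 53C26, 53D20
\end{abstract}

\section{Introduction}

Beauville \cite{Be} raised the problem of finding, and if possible classifying, the isolated symplectic singularities with trivial local fundamental group. The classical ones are the closures $\bar{O}_{min}$ of minimal nilpotent orbits outside type $C$. Others were found in dimension 4 in \cite{BBFJLS} and \cite{Ber}, and further families of isolated symplectic singularities appear among Coulomb branches \cite{BLSS}. Namikawa \cite{Na 2} obtained examples in all dimensions as Hamiltonian reductions by a torus; for their links see \cite{BGM}. His examples are not {\bf Q}-factorial. He asked for {\bf Q}-factorial ones, especially in dimension $\geq 8$, where the question meets the LeBrun--Salamon conjecture.

That conjecture has now been proved (\cite{OAI}, \cite{HLW}, \cite{Fu}): if the conical $\C^*$-action is free outside the vertex, then the singularity is homogeneous. The proof consists in producing symmetries. One may hope that, at least in higher dimensions, some symmetry survives without the freeness. Indeed, as far as I know, every example of dimension $\geq 6$ in the literature has a non-trivial Hamiltonian torus action. In this note we show that this hope fails, even for factorial singularities. We do not solve the classification problem, and we obtain examples without symmetry only in dimensions 6 and 8.

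Let $U_1$, $U_2$, $U_3$ be symplectic vector spaces of dimension 2. Put $G_i := SL(U_i)$ and $G := G_1 \times G_2 \times G_3$. Consider the 26-dimensional representation
$$V := U_1 \oplus U_2 \oplus U_3 \oplus (U_1 \otimes S^2U_2) \oplus (U_2 \otimes S^2U_3) \oplus (U_1 \otimes U_2 \otimes U_3).$$
Each summand has a $G$-invariant symplectic form. Let $\omega$ be their sum and let $\mu: V \to \mathfrak{g}^*$ be the quadratic moment map. Define
$$X := \mu^{-1}(0)\git G = \mathrm{Spec}\: R, \qquad R := \C[\mu^{-1}(0)]^G.$$
The ring $R$ is graded by the degree of polynomials on $V$. We write $\pi: \mu^{-1}(0) \to X$ for the quotient map and put $\bar{0} := \pi(0)$.

\begin{Thm}\label{main}
The variety $X$ is a conical symplectic variety of dimension $8$ whose only singular point is $\bar{0}$. Moreover:

(1) $\pi_1(X - \{\bar{0}\})$ and $\pi_2(X - \{\bar{0}\})$ are trivial.

(2) $R$ is a unique factorization domain.

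(3) $R$ has no non-zero derivation of negative degree, and every derivation of degree $0$ is a multiple of the Euler derivation.
\end{Thm}

The 6-dimensional example is Theorem \ref{six}. The summands of $V$ are familiar: $U \otimes S^2U'$ occurs in Kraft--Procesi \cite{KP}, and the triple tensor product in Moore--Tachikawa \cite{MT}. The point is to combine them so that the action is free on the semistable part of $\mu^{-1}(0)$, while no summand is repeated.

We first describe $\mu$. Indices are taken modulo 3. For use in \S 2, we work in the larger space $V \oplus (U_3 \otimes S^2U_1)$, and write its points as
$$x = (u_i, A_i, B), \qquad u_i \in U_i, \quad A_i \in U_i \otimes S^2U_{i+1}, \quad B \in U_1 \otimes U_2 \otimes U_3.$$
Thus $V = \{A_3 = 0\}$. We also put $V' := \{B = 0\}$.

For $\dim U = 2$ we identify $\mathfrak{sl}(U)$ and its dual with $S^2U$. The nilpotent elements are then the squares. Let $W$ be a space with a non-degenerate symmetric form, and let $f, f'$ be a symplectic basis of $U$. The moment map of $SL(U)$ on $U \otimes W$ sends $A = f \otimes a + f' \otimes a'$ to
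$$q(A) := (a,a)f^2 + 2(a,a')ff' + (a',a')f'^2.$$
If $W = S^2U'$, the moment map $r(A)$ of $SL(U')$ is a fixed non-zero multiple of $[a,a']$. Hence the components of $\mu$ are
$$\mu_i(x) = u_i^2 + q(A_i) + r(A_{i-1}) + q_i(B) \in S^2U_i,$$
where $q_i$ is $q$ for $U = U_i$ and $W = U_{i+1} \otimes U_{i+2}$. We will use three elementary facts.
\vspace{0.2cm}

(a) $r(A) = 0$ if and only if $A$ is a decomposable tensor.

(b) $r(A)$ is a square if and only if $q(A)$ is a square. In fact, $([a,a'],[a,a'])$ is a fixed non-zero multiple of $(a,a)(a',a') - (a,a')^2$.

(c) $q_i(B) = 0$ if and only if the image of $B: U_i^* \to U_{i+1} \otimes U_{i+2}$ consists of decomposable tensors.
\vspace{0.2cm}

A point $x$ is called {\em unstable} if $\lim_{s \to 0}\lambda(s)\cdot x = 0$ for some 1-parameter subgroup $\lambda$. By the Hilbert--Mumford criterion, the unstable points of $\mu^{-1}(0)$ form the fiber $N := \pi^{-1}(\bar{0})$.

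\begin{Claim}\label{basic}
Let $A \in U \otimes S^2U'$, $u \in U$ and $v, v' \in U'$ satisfy
$$u^2 + q(A) = 0, \qquad v^2 + v'^2 + r(A) = 0.$$
Then $(A,u,v,v')$ is unstable for $SL(U) \times SL(U')$.
\end{Claim}

{\em Proof}. By (b), $r(A)$ is a square, and so is $(v + \sqrt{-1}v')(v - \sqrt{-1}v')$. Either one of the two factors is zero, or they are proportional. In both cases there is a basis $g, g'$ of $U'$ with $v, v' \in \C g$ and $r(A) \in \C g^2$. Let $\lambda$ act on $g$, $g'$ with weights $1$, $-1$. It remains to define $\lambda$ on $U$.

Assume $r(A) = 0$. By (a) and the first equation, there is a vector $f \ne 0$ with $A \in f \otimes S^2U'$ and $u \in \C f$. Give $f$ the weight $3$. Then all weights occurring in $(A,u,v,v')$ are positive.

Assume $r(A) \ne 0$. The vectors $a$ and $a'$ are orthogonal to $[a,a']$, hence to $g^2$. Therefore
$$A = f_0 \otimes gg' + f_1 \otimes g^2$$
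for a basis $f_0, f_1$ of $U$. Then $q(A) \in \C f_0^2$, so that $u \in \C f_0$. Give $f_0$, $f_1$ the weights $1$, $-1$. Again all weights that occur are positive. $\square$

\begin{Claim}\label{odd}
Let $x$ be a point of $V$ or $V'$ with $\mu(x) = 0$. If $x$ is fixed by an element $t \in G$ of odd prime order, then $x$ is unstable.
\end{Claim}

{\em Proof}. We may assume that $t = (t_1,t_2,t_3)$ is diagonal, $t_i = \mathrm{diag}(s_i,s_i^{-1})$. Put $I := \{i \mid s_i \ne 1\}$. For $i \in I$, none of $s_i$, $s_i^2$, $s_i^4$ equals $1$. In particular $u_i = 0$, and the $t_i$-fixed part of $S^2U_i$ is spanned by a vector $h_i$ of weight zero with $(h_i,h_i) = 1$.
\vspace{0.1cm}

{\em Case $I = \{j\}$}. Then $u_j$, $A_j$ and $B$ vanish, and $A_{j+2} = v' \otimes h_j$ with $v' \in U_{j+2}$. The equations $\mu_{j+1} = \mu_{j+2} = 0$ read
$$u_{j+1}^2 + q(A_{j+1}) = 0, \qquad u_{j+2}^2 + v'^2 + r(A_{j+1}) = 0.$$
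By Claim \ref{basic}, $x$ is unstable.
\vspace{0.1cm}

{\em Case $I = \{k+1,k+2\}$}. Let $T$ be the diagonal torus of $G_{k+1} \times G_{k+2}$. We have $u_{k+1} = u_{k+2} = A_{k+2} = 0$ and $A_k = u' \otimes h_{k+1}$. The characters $(1,2)$ and $(1,-2)$ of $T$ are not both trivial on $t$, and neither are $(1,1)$ and $(1,-1)$. Hence, for some $\psi = (1,\pm 2)$ and $\chi = (1,\pm 1)$,
$$A_{k+1} = z\,e_{\psi} + w\,e_{-\psi}, \qquad B = y_+ \otimes e_{\chi} + y_- \otimes e_{-\chi}.$$
Here $z, w \in \C$, $y_{\pm} \in U_k$, and the $e$'s are weight vectors, normalized by $2(e_{\chi},e_{-\chi}) = 1$. The moment map of $T$ at $x$ is $c\,zw\,\psi + c'(y_+ \wedge y_-)\chi$ with $c, c' \ne 0$. As $\psi$ and $\chi$ are linearly independent, $\mu(x) = 0$ gives
$$zw = 0, \qquad y_+ \wedge y_- = 0, \qquad u_k^2 + u'^2 + y_+y_- = 0.$$
By the same independence, we can prescribe the values of $\psi$ and $\chi$ on a rational 1-parameter subgroup of $T$. Choose the value of $\psi$ so that $A_{k+1}$ has positive weight.

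If $y_+y_- \ne 0$, it is a square $f^2$. Factoring $u_k^2 + u'^2$ as before, we see that $u_k$, $u'$, $y_+$, $y_-$ all lie in $\C f$. Give $f$ the weight $1$ and $\chi$ the value $0$. If $y_+y_- = 0$, say $y_- = 0$, then $u_k$ and $u'$ lie on a line $\C f$. Give $f$ the weight $1$ and $\chi$ the value $2$. In both cases all weights occurring in $x$ are positive.
\vspace{0.1cm}

{\em Case $I = \{1,2,3\}$}. All $u_i$ vanish. For the diagonal torus of $G$, each of $A_1$, $A_2$, $A_3$, $B$ involves at most one pair $\pm\rho$ of weights. These $\rho$ have respectively the form
$$(1,\pm 2,0), \qquad (0,1,\pm 2), \qquad (\pm 2,0,1), \qquad (\pm 1,\pm 1,1).$$
For $B$, note that two different pairs contain weights which differ in exactly one coordinate $i$, and this would force $s_i^2 = 1$. Since $A_3 = 0$ or $B = 0$, we are concerned with the first two vectors and only one of the last two. These are linearly independent, because they are so modulo 2. The moment map of the torus now shows that at most one weight of each pair occurs in $x$. Thus the weights occurring in $x$ are linearly independent, and some 1-parameter subgroup is positive on all of them. $\square$

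\begin{Claim}\label{free}
Let $x$ be a point of $V$ or $V'$ with $\mu(x) = 0$. If $x$ is not unstable, then its orbit is closed and its stabilizer $G_x$ is trivial.
\end{Claim}

{\em Proof}. The closure of $G\cdot x$ contains a non-zero closed orbit. If that orbit has dimension $9$, it must be $G \cdot x$ itself. So we may assume that $G \cdot x$ is closed. Then $G_x$ is reductive by Matsushima's theorem. By Claim \ref{odd} it contains no element of odd prime order; hence it is a finite 2-group. If $G_x \ne 1$, it contains an element $t$ of order 2. We have $t_i = \pm 1$. Put $J := \{i \mid t_i = -1\}$. For $j \in J$, both $u_j$ and $A_j$ vanish.

Suppose that $B = 0$, and take $j \in J$. Then $\mu_j(x) = r(A_{j-1}) = 0$, and $A_{j-1} = f \otimes a$ by (a). The stabilizer of $a \in S^2U_j$ in $G_j$ has positive dimension and fixes $x$. This is impossible, since $G_x$ is finite.

Hence $B \ne 0$, and $\vert J \vert$ is even. Write $J = \{k+1,k+2\}$. The only components of $x$ that can be non-zero are $u_k$, $A_k$ and $B$. The group $G_{k+2}$ fixes the first two, and $\mu_{k+2}(x) = q_{k+2}(B) = 0$. If the image of $B: U_{k+2}^* \to U_k \otimes U_{k+1}$ were a line, a non-trivial unipotent subgroup of $G_{k+2}$ would fix $x$. So, by (c), the image is a plane of decomposable tensors. Such a plane is $v \otimes U_{k+1}$ or $U_k \otimes v$.

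In the first case $B = v \otimes \varphi$, where $v \in U_k$ and $\varphi \in U_{k+1} \otimes U_{k+2}$ is non-degenerate. Then $q_{k+1}(B) = 0$. Hence $r(A_k) = 0$ and $A_k = f \otimes a$. Each element of $G_{k+1}$ extends to an element of $G_{k+1} \times G_{k+2}$ which fixes $\varphi$. Applying this to the stabilizer of $a$, we see that $G_x$ is infinite, a contradiction.

In the second case $B = \varphi \otimes v$, where $v \in U_{k+1}$ and $\varphi \in U_k \otimes U_{k+2}$, with $(\varphi,\varphi) = 1$. Then $q_k(B) = 0$ and $q_{k+1}(B) = v^2$. By Claim \ref{basic}, a 1-parameter subgroup of $G_k \times G_{k+1}$ contracts $(A_k,u_k,v,0)$ to zero. Choose its component in $G_{k+2}$ so that $\varphi$ is fixed. Then it contracts $x$ to zero, which is again a contradiction. $\square$
\vspace{0.2cm}

From now on $\mu^{-1}(0)$ is the scheme-theoretic fiber in $V$. We write $\dim V = 2\dim G + 2n$, so that $n = 4$, and put $P := \mu^{-1}(0) - N$.

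\begin{Claim}\label{geom}
The fiber $\mu^{-1}(0)$ is a normal irreducible complete intersection, in which $N$ has codimension $\geq n$. The map $P \to X - \{\bar{0}\}$ is a principal $G$-bundle, and $X$ is a symplectic variety of dimension $2n$, smooth outside $\bar{0}$.
\end{Claim}

{\em Proof}. We first show that $N$ is isotropic, as is familiar for the nilpotent varieties of quivers \cite{Lus}. For a 1-parameter subgroup $\lambda$, let $V^+_{\lambda}$ be the sum of the weight spaces of positive weight. It is an isotropic subspace, and up to $G$ there are finitely many such subspaces. Hence an irreducible component $\Lambda$ of $N$ is the closure of $G \cdot \Lambda'$ for some irreducible $\Lambda' \subset V_{\lambda}^+$. At a general point $x \in \Lambda'$ we have $T_x\Lambda = \mathfrak{g}\cdot x + T_x\Lambda'$. Since $\mu$ vanishes on $\Lambda$, the space $\mathfrak{g} \cdot x$ is $\omega$-orthogonal to $T_x\Lambda$. Also $T_x\Lambda' \subset V_{\lambda}^+$. Thus $T_x\Lambda$ is isotropic and
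$$\dim N \le \dim G + n.$$

Every component of $\mu^{-1}(0)$ has dimension $\geq \dim G + 2n$, and therefore meets $P$. The differential $d\mu_x$ is surjective exactly when $G_x$ is finite. By Claim \ref{free}, $P$ is smooth of dimension $\dim G + 2n$. It follows that $\mu^{-1}(0)$ is a complete intersection and that $N$ has codimension $\geq n$. By Serre's criterion $\mu^{-1}(0)$ is normal. Being a cone, it is connected, hence irreducible.

The group $G$ acts on $P$ freely with closed orbits. By Luna's slice theorem \cite{Lun}, $P \to X - \{\bar{0}\}$ is a principal bundle. Hence $X - \{\bar{0}\}$ is smooth of dimension $2n$, and $\omega$ descends to a symplectic form of degree 2 on it. The variety $X$ is normal and its singular locus has codimension $\geq 4$. In this situation the form automatically extends to a resolution [\cite{Be}, (1.2)]. $\square$

\begin{Claim}\label{top}
Assertions (1) and (2) hold.
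\end{Claim}

{\em Proof}. The singular locus of $\mu^{-1}(0)$ lies in $N$, so it has codimension $\geq 4$.

(1) Let $Q \subset \mathbf{P}(V)$ be the smooth locus of the projectivization of $\mu^{-1}(0)$. A general 3-dimensional linear section $Q'$ of $Q$ is a smooth projective complete intersection. We use the Lefschetz theorem for a smooth connected quasi-projective variety: the inclusion of a general linear section of dimension $m$ induces isomorphisms on $\pi_i$ for $i < m$ [\cite{GM}, Part II, 1.2]. It gives $\pi_i(Q') \cong \pi_i(Q)$ for $i \le 2$. The classical Lefschetz theorem gives $\pi_i(Q') \cong \pi_i(\mathbf{P}(V))$ for $i \le 2$. Hence, in the homotopy exact sequence
$$0 \to \pi_2(\mu^{-1}(0)_{reg}) \to \pi_2(Q) \to \pi_1(\C^*) \to \pi_1(\mu^{-1}(0)_{reg}) \to \pi_1(Q) = 1,$$
the map $\pi_2(Q) \to \pi_1(\C^*)$ is an isomorphism, as it is for $\mathbf{P}(V)$. So $\mu^{-1}(0)_{reg}$ is 2-connected. The same holds for $P$, whose complement in this manifold has complex codimension $\geq 3$. Since $G$ is connected and simply connected, the base $X - \{\bar{0}\}$ of the $G$-bundle $P$ is 2-connected.

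(2) We argue as in \cite{KLS}. By Grothendieck's theorem [\cite{Gr}, XI, 3.14], a complete intersection local ring which is regular in codimension $\le 3$ is factorial. Thus $\mu^{-1}(0)$ is locally factorial. The class group of a positively graded normal domain equals that of its local ring at the vertex [\cite{Fo}, 10.3]. Hence $\C[\mu^{-1}(0)]$ is a unique factorization domain. Its units are constants, and $G$ is connected with no non-trivial character. Therefore the prime factors of an invariant element are invariant, which proves (2). $\square$

\begin{Claim}\label{lift}
Every homogeneous derivation of $R$ is induced by a $G$-invariant derivation of $\C[\mu^{-1}(0)]$ of the same degree.
\end{Claim}

{\em Proof}. The affine variety $\mu^{-1}(0)$ is Cohen--Macaulay and $N$ has codimension $\geq 3$. So $H^0(P,\mathcal{O}_P) = \C[\mu^{-1}(0)]$ and $H^1(P,\mathcal{O}_P) = 0$. By the exact sequence
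$$0 \to \mathfrak{g} \otimes \mathcal{O}_P \to \Theta_P \to \pi^*\Theta_{X - \{\bar{0}\}} \to 0,$$
the map $H^0(P,\Theta_P) \to H^0(P,\pi^*\Theta_{X - \{\bar{0}\}})$ is surjective. As $G \times \C^*$ is reductive, it remains surjective on the $G$-invariant parts of each degree. $\square$
\vspace{0.2cm}

We can now prove (3). The ring $\C[\mu^{-1}(0)]$ is generated by its degree one part $V^*$. A derivation of degree $\le -2$ is therefore zero. An invariant derivation of degree $-1$ is an invariant vector of $V$, and is also zero.

An invariant derivation $\delta$ of degree $0$ is given by a $G$-endomorphism of $V^*$. The six summands $V_{\alpha}$ of $V$ are irreducible and pairwise non-isomorphic, so $\delta$ acts on $V_{\alpha}^*$ by a scalar $c_{\alpha}$. It must preserve the quadratic part of the ideal of $\mu^{-1}(0)$. This part is spanned by the components of $\mu_1$, $\mu_2$ and $\mu_3$, which form three non-isomorphic irreducible $G$-modules. Hence $\delta\mu_i$ is a scalar multiple of $\mu_i$. On the other hand,
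$$\mu_i = \sum_{\alpha} \mu_i\vert_{V_{\alpha}}, \qquad \delta\mu_i = \sum_{\alpha} 2c_{\alpha}\,\mu_i\vert_{V_{\alpha}}.$$
So $c_{\alpha} = c_{\beta}$ whenever some $G_i$ acts non-trivially on both $V_{\alpha}$ and $V_{\beta}$. The summands $U_1 \otimes S^2U_2$ and $U_2 \otimes S^2U_3$ link the three factors of $G$; hence all the $c_{\alpha}$ are equal. By Claim \ref{lift} this proves (3).

Finally, $\bar{0}$ is a singular point, because a graded polynomial ring has derivations of negative degree. This completes the proof of Theorem \ref{main}.
\vspace{0.2cm}

{\bf Symmetries of the germ}. Let $H$ be a connected reductive group acting effectively on the germ $(X,\bar{0})$. It acts faithfully and completely reducibly on $\mathfrak{m}/\mathfrak{m}^2$, where $\mathfrak{m}$ is the maximal ideal. By (3), every element of $\mathrm{Lie}(H)$ has the form $cE + \delta_+$, where $E$ is the Euler derivation and $\delta_+$ is a series of derivations of positive degree. The elements with $c = 0$ form an ideal which acts nilpotently on $\mathfrak{m}/\mathfrak{m}^2$, and such an ideal is zero. Hence $\dim H \le 1$. Moreover, $cE + \delta_+$ does not preserve $\omega$ if $c \ne 0$. Thus {\em no non-trivial torus acts symplectically on the germ}. In particular, the germ is not isomorphic to that of a minimal nilpotent orbit closure or of a toric hyperk\"{a}hler variety.

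\section{Further generalization}

Let $G$ be any connected, simply connected semisimple group. Let $V$ be a symplectic representation with $\dim V = 2\dim G + 2n$, where $n \geq 3$. Consider the following two conditions.
\vspace{0.2cm}

(*) Every point of $\mu^{-1}(0)$ with non-trivial stabilizer is unstable.
\vspace{0.2cm}

(**) The points of $\mu^{-1}(0)$ with infinite stabilizer form a set of dimension at most $\dim V - \dim G - 4$.

\begin{Prop}\label{general}
If (*) holds and $n \geq 4$, then (**) holds. If (*) and (**) hold, then $\mu^{-1}(0)\git G$ is a conical symplectic variety of dimension $2n$, smooth outside the vertex, which satisfies (1) and (2) of Theorem \ref{main} and the conclusion of Claim \ref{lift}.
\end{Prop}

{\em Proof}. Under (*), all orbits in $P$ have the same dimension, so they are closed. The proofs of Claims \ref{geom} and \ref{lift} then apply without change. The bound $\dim N \le \dim G + n$ gives (**) when $n \geq 4$. In the proof of Claim \ref{top}, the inequality $n \geq 4$ served only to show that the singular locus of $\mu^{-1}(0)$ has codimension $\geq 4$, and this is (**). $\square$
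\vspace{0.2cm}

We apply this to $G = G_1 \times G_2 \times G_3$ and the 24-dimensional representation
$$V' = U_1 \oplus U_2 \oplus U_3 \oplus (U_1 \otimes S^2U_2) \oplus (U_2 \otimes S^2U_3) \oplus (U_3 \otimes S^2U_1).$$
Let $X'$ be its Hamiltonian reduction.

\begin{Thm}\label{six}
The variety $X'$ is a conical symplectic variety of dimension $6$ whose only singular point is the vertex. It satisfies (1), (2) and (3) of Theorem \ref{main}.
\end{Thm}

{\em Proof}. Condition (*) follows from Claim \ref{free}. For (**) we must show that the points of $\mu^{-1}(0)$ with infinite stabilizer form a set of dimension $\le 11$.

Such a point is fixed by an element $t$ of order 3, or is killed by a nilpotent element $\xi \ne 0$ of $\mathfrak{g}$. Up to conjugacy, $t$ or $\xi$ is determined by the set $I$ of indices where it has a non-trivial component. Let $W \subset V'$ be the subspace fixed by $t$, or killed by $\xi$. The $G$-translates of $W$ depend on at most $p$ parameters, where $p = 2\vert I \vert$ for $t$, and $p = 2\vert I \vert - 1$ for the line $\C\xi$. If a linear subspace $W' \subset W$ meets the cone $\mu^{-1}(0)$ only at $0$, then
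$$\dim G \cdot (W \cap \mu^{-1}(0)) \le \dim W - \dim W' + p.$$
The numbers are as follows.
$$\begin{array}{c|ccc|ccc}
 & & t & & & \xi & \\ \hline
\vert I \vert & 1 & 2 & 3 & 1 & 2 & 3 \\ \hline
\dim W & 12 & 6 & 6 & 16 & 11 & 9 \\
\dim W' & 4 & 2 & 1 & 6 & 4 & 3 \\
p & 2 & 4 & 6 & 1 & 3 & 5 \\ \hline
\dim W - \dim W' + p & 10 & 8 & 11 & 11 & 10 & 11
\end{array}$$
For $t$, the dimension of $W$ is the number of weights trivial on $t$. For $\xi$, it is the number of irreducible summands of $V'$ under the diagonal $SL_2 \subset \prod_{i \in I}G_i$.

In four of the six columns we take $W' := W \cap (U_1 \oplus U_2 \oplus U_3)$, on which $\mu = (u_1^2,u_2^2,u_3^2)$. For $t$ with $\vert I \vert = 3$, we take a line in $W$ on which the moment map of the diagonal torus is non-zero. For $\xi$ with $I = \{j\}$, we add to $W \cap (U_1 \oplus U_2 \oplus U_3)$ a line $\C A \subset U_{j+1} \otimes S^2U_{j+2}$ such that $q(A)$ is not a square. On this space the equation $\mu_{j+1} = u_{j+1}^2 + s^2q(A) = 0$ forces the coefficient $s$ of $A$ to vanish.

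This proves (**), and Proposition \ref{general} applies. The six summands of $V'$ are non-trivial, irreducible and pairwise non-isomorphic, and they link the three factors of $G$. So (3), and the singularity of the vertex, follow exactly as in \S 1. $\square$
\vspace{0.2cm}

{\bf Remark}. Condition (**) cannot be omitted when $n = 3$. The representation $U^{\oplus 6}$ of $SL(U)$ satisfies (*), but its reduction is $\bar{O}_{min}$ for $\mathfrak{so}_6 \cong \mathfrak{sl}_4$, which is not {\bf Q}-factorial.

\section{Contact structures}

Let $Y$ be $X$ or $X'$. The element $(-1,-1,-1) \in G$ acts as $-1$ on $V$ and on $V'$, so the coordinate ring of $Y$ lies in even degrees. After halving the degrees we get a conical $\C^*$-action with $wt(\omega) = 1$. The quotient
$$Z := (Y - \{\bar{0}\})/\C^*$$
is a contact Fano orbifold (cf. [\cite{Na 1}, \S 2]). Let $L$ be its contact line bundle. The complement of the zero section of $L^{-1}$ is the 2-connected manifold $Y - \{\bar{0}\}$.

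\begin{Cor}\label{contact}
The contact Fano orbifold $Z$, of dimension $7$ or $5$, has Picard number one. We have $H^0(Z,L) = 0$ and $H^0(Z,\Theta_Z) = 0$.
\end{Cor}

{\em Proof}. By (2), every prime divisor of $Z$ is cut out by a homogeneous function on $Y$; hence the Picard number is one. Since $H^1(Z,\mathcal{O}_Z) = 0$, a vector field on $Z$ lifts to a derivation of degree $0$ on $Y$, so it is zero by (3). Sections of $L$ correspond bijectively to contact vector fields, and vanish as well. $\square$

\begin{Cor}\label{sasaki}
There exist compact 2-connected 3-Sasakian manifolds of dimension $15$ and $11$ whose groups of 3-Sasakian automorphisms are finite.
\end{Cor}

{\em Proof}. Give $V$ (resp. $V'$) a flat hyperk\"{a}hler structure invariant under $K := SU(2)^3$, with holomorphic symplectic form $\omega$. By the Kempf--Ness theorem, a zero of the hyperk\"{a}hler moment map has a closed $G$-orbit, and the quotient of the zero set by $K$ is $Y$. By Claim \ref{free}, $K$ acts freely on the intersection of the zero set with the unit sphere. The quotient $S$ of this intersection is thus a compact 3-Sasakian manifold, by the reduction theorem of \cite{BGM}. Its cone is $Y - \{\bar{0}\}$, so $S$ is 2-connected.

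The automorphisms of the 3-Sasakian structure form a compact Lie group. An element of its Lie algebra gives a $\C^*$-invariant holomorphic vector field on $Y - \{\bar{0}\}$ which preserves $\omega$. Since $Y$ is normal, homogeneous holomorphic functions on $Y - \{\bar{0}\}$ are regular, and this field is a derivation of degree $0$. By (3) it is a multiple of the Euler field. As it preserves $\omega$, it is zero. $\square$
\vspace{0.2cm}

At the end of \cite{Na 2}, Namikawa asks for a {\bf Q}-factorial conical symplectic variety subject to four conditions. It should (i) have dimension $\geq 8$ and differ from $\bar{O}_{min}$, (ii) have an isolated singularity, (iii) have simply connected smooth locus, and (iv) have free conical action outside the vertex. By \cite{OAI} and \cite{HLW}, every contact Fano manifold is homogeneous, so the four conditions cannot hold together. Our $X$ satisfies (i), (ii) and (iii). By Corollary \ref{contact}, these three conditions and factoriality do not produce even one vector field on $Z$.

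Every symplectic singularity is now known to be conical \cite{XZ}, and in fact a hyperk\"{a}hler cone \cite{Od}. Beauville's problem is therefore that of classifying the compact simply connected 3-Sasakian manifolds. Our examples show that, in dimensions 11 and 15, a classification cannot start from the existence of an infinitesimal automorphism. I do not know whether an isolated symplectic singularity of dimension $\geq 10$ with trivial local fundamental group always has a non-trivial Hamiltonian torus action.

\end{document}
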